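\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem*{TI}{Theorem I}
\newtheorem*{TII}{Theorem II}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bn}{\mathbf n}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Unique continuation for anisotropic elasticity]{Unique continuation principle for anisotropic elasticity\\ and for plane elliptic systems with double characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide whether unique continuation holds for the system of linear elasticity with a general anisotropic tensor. In the plane it holds, with a H\"older estimate, for every tensor of class $C^{1,1}$, and it fails for a tensor which is of class $C^{1,\alpha}$ for all $\alpha<1$. In three or more dimensions it fails for a tensor of class $C^\infty$. The positive result is proved for plane elliptic systems of any order whose characteristics are at most double, with no condition on the set where they meet.
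\end{abstract}
\maketitle

\section{Introduction}
We study unique continuation for the system of linear elasticity
\begin{equation}\label{el}
\dv\bigl(\bC\,E(v)\bigr)=0,\qquad E(v):=\tfrac12(\nabla v+\nabla v^T),\qquad v:\Omega\to\R^d,
\end{equation}
where $\Omega\subset\R^d$ is open and connected. Here $\bC=\bC(z)$ is an \emph{elastic tensor}, that is, a symmetric linear map of the space of real symmetric $d\times d$ matrices such that $c_0|X|^2\le \bC X:X\le c_0^{-1}|X|^2$, with $c_0>0$ independent of $z$. No material symmetry is assumed. For $d=2$ we also treat the equation of anisotropic Kirchhoff--Love plates,
\begin{equation}\label{pl}
\dv\dv\bigl(\bC\,\nabla^2u\bigr)=0.
\end{equation}
The continuation principle asserts that a solution which vanishes in a nonempty open subset of $\Omega$ is identically zero.

The difficulty of the problem lies in the complex characteristics. For $f,\zeta\in\C^d$ put $f\odot\zeta:=\frac12(f\otimes\zeta+\zeta\otimes f)$, and define the symbol of \eqref{el} by $\Gamma(\zeta)f:=\bC(f\odot\zeta)\,\zeta$. For instance, the plane tensor given by $\bC X:X=2|X|^2+\gamma X_{11}^2$ has
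\begin{equation}\label{ex}
\det\Gamma(1,\mu)=2r^2+2\gamma r-\gamma,\qquad r=1+\mu^2.
\end{equation}
When $\gamma=0$ the medium is isotropic and $\mu=\pm i$ are double roots. For small $\gamma$ these roots split by an amount of order $|\gamma|^{1/2}$. Thus the roots of a $C^\infty$ tensor need not be Lipschitz functions of the point.

For isotropic media the continuation principle is well understood. In \cite{DR}, Dehman and Robbiano proved it for smooth Lam\'e coefficients. Strong and quantitative forms with less regularity were obtained in \cite{AM}, \cite{Es} and \cite{LNUW}, among others.

In \cite{NW}, Nakamura and Wang proved it for anisotropic plane media with Lipschitz coefficients, under an assumption on the regularity of the eigenvectors of an associated first order system. In \cite{KW}, Kenig and Wang treated further classes of plane media, and gave counterexamples for general second order elliptic systems. For \eqref{pl} with $\bC\in C^{1,1}$, Morassi, Rosset and Vessella proved in \cite{MRV} a three sphere inequality under a dichotomy condition: the discriminant of the symbol is either identically zero or bounded away from zero. To our knowledge the question for a general tensor has remained open, both in the plane and in space.

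These hypotheses reflect the state of the theory of elliptic equations with multiple characteristics. Simple roots were treated by Carleman \cite{Car} in two variables and by Calder\'on \cite{Cal} in general. Multiple roots, in particular double ones, were treated in \cite{Do}, \cite{Mi}, \cite{H1}, \cite{Pe}, under regularity conditions on the roots or on the Jordan structure. Double roots which are not smooth were considered by Watanabe \cite{W} for scalar operators in two variables; see also \cite{Z}. As far as we know, the latter results are qualitative and do not reach coefficients of class $C^{1,1}$. In the opposite direction, Pli\'s \cite{P1} constructed smooth scalar elliptic equations without unique continuation, among them one of order four in three variables; see also \cite{H2}.

Our approach is related to the lower estimate proved by Isaza \cite[Section 4]{Is} for high order equations of Korteweg-de Vries type, which develops the method of \cite{EKPV} (see \cite{HHZ} for a related estimate for Schr\"odinger equations). There the power $(\partial_x-\psi_x)^n$ is split into symmetric and antisymmetric parts, and their commutator is shown to control the derivative of each order $j<n$ with the factor $\psi_{xx}^{1/2}|\psi_x|^{n-1-j}$. Hence the slope and the convexity of the weight $\psi$ play separate roles, and a perturbation of order $n-1$ is absorbed by the convexity alone. A similar separation of roles appears at a double root $\lambda\pm\sqrt b$. Near such a root the operator is a perturbation of the square of a first order operator, and the square gains a full power of the convexity. A weight with slope $\tau$ must then have convexity at least $\tau|\nabla\sqrt b|$, which is unbounded. The new observation is that, for $b\in C^{1,1}$, this convexity can be placed exactly where it is needed without increasing the slope.

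We formulate the positive result for systems of any order. Let
\begin{equation*}
Pu:=\sum_{j=0}^n a_j(x,y)\,\partial_x^{n-j}\partial_y^ju,\qquad n\ge1,
\end{equation*}
where the $a_j$ are complex square matrices. We call $(a_0,\dots,a_n)$ \emph{admissible} if $a_n$ is invertible and the polynomial $\det\sum_ja_j\mu^j$ has no real root and no root of multiplicity greater than two.

\begin{TI}
Let $\Omega\subset\R^2$ be open and connected. Suppose that $a_j\in W^{2,\infty}(\Omega)$ and that $(a_0,\dots,a_n)$ takes its values in a compact set $\mathcal K$ of admissible tuples. Let $K>0$, and let $\omega,G$ be nonempty open sets with compact closure in $\Omega$. Then there are $C>0$ and $\nu\in(0,1)$ such that every $u\in H^n_{loc}(\Omega)\cap H^{n-1}(\Omega)$ with
\begin{equation}\label{ineq}
|Pu|\le K\sum_{|\alpha|<n}|\partial^\alpha u|\quad\text{a.e. in }\Omega
\end{equation}
satisfies
\begin{equation}\label{hol}
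\|u\|_{H^{n-1}(G)}\le C\,\|u\|_{H^{n-1}(\omega)}^{\nu}\,\|u\|_{H^{n-1}(\Omega)}^{1-\nu}.
\end{equation}
The constants depend only on $\Omega,\omega,G,\mathcal K,K$ and a bound for the norms $\|a_j\|_{W^{2,\infty}}$. In particular, if $u=0$ in $\omega$, then $u\equiv0$.
\end{TI}

The condition on the multiplicities is automatic for real scalar elliptic operators of order four and for real elliptic $2\times2$ systems of order two. Vanishing in an open set cannot be replaced by vanishing to infinite order at a point, in view of the examples of Alinhac \cite{Al}. The next theorem answers the question for elasticity. It also shows that the regularity required in Theorem I is optimal in the H\"older scale. We write $z=(x,y)\in\R^{d-1}\times\R$.

\begin{TII}
{\rm(i)} Let $d=2$, let $\Omega,\omega,G$ be as in Theorem I, and let $\bC\in W^{2,\infty}(\Omega)$ be an elastic tensor. Then every solution $v\in H^1(\Omega)$ of \eqref{el} satisfies
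\begin{equation*}
\|v\|_{L^2(G)}\le C\,\|v\|_{L^2(\omega)}^{\nu}\,\|v\|_{L^2(\Omega)}^{1-\nu},
\end{equation*}
where $C$ and $\nu\in(0,1)$ depend only on $\Omega,\omega,G,c_0$ and $\|\bC\|_{W^{2,\infty}}$. The same holds for the solutions $u\in H^2(\Omega)$ of \eqref{pl}.

{\rm(ii)} There is an elastic tensor in $\R^2$, of class $C^{1,\alpha}$ for all $\alpha<1$, for which \eqref{el} has a nonzero $C^\infty$ solution that vanishes for $y\ge0$. There is also a tensor with this regularity for which \eqref{pl} has a nonzero $C^3$ solution that vanishes for $y\ge 0$.

{\rm(iii)} For every $d\ge3$ there is an elastic tensor of class $C^\infty$ in $\R^d$ for which \eqref{el} has a nonzero $C^\infty$ solution that vanishes for $y\ge0$.
\end{TII}

The examples use the method of Pli\'s \cite{P1}, \cite{P2}, in which modes of increasing frequency are pasted together. The idea of following a branching root by turning the direction of the frequency also goes back to \cite{P1}, and that of absorbing the errors in divergence form coefficients to Miller \cite{Ml}. Our part is to carry this out within the class of elastic tensors.

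Section \ref{sw} contains the construction of the weight, and Section \ref{sc} the resulting Carleman estimate. In Section \ref{sd} we give a criterion for a layered medium to admit, after a smooth perturbation, a solution supported in a half space. Theorems I and II are proved in Section \ref{sm}.

We use $C$ and $c$ for positive constants whose value may differ at each occurrence, and $O(g)$ for a quantity bounded by $Cg$. The disc with center $z_0$ and radius $r$ is $B(z_0,r)$, and $B_r:=B(0,r)$. The products $f\cdot\zeta$ and $X:Y$ are bilinear, and $|\cdot|$ is the Hermitian norm of a vector or a tensor. For functions on $\R^2$ we put
$$\|f\|_{2,\infty}:=\max\{\|f\|_{L^\infty},\|\nabla f\|_{L^\infty},\|\nabla^2f\|_{L^\infty}\}.$$

\section{Square roots and convex weights}\label{sw}
Here we attach to a function $b$ of class $C^{1,1}$ a function $w$, which measures the cost of extracting a square root of $b$ at frequency $t$, and a function $\Theta$ with bounded slope and with convexity of size $w$.

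We need the following standard partition of unity (see \cite[Section 1.4]{H3}). Let $h:\R^2\to(0,\infty)$ have Lipschitz constant at most $1$. Then there are discs $D_j=B(z_j,h(z_j)/10)$, which form a locally finite covering with bounded overlap, and real functions $\chi_j\in C_0^\infty(D_j)$ such that
\begin{equation}\label{part}
\sum_j\chi_j^2=1,\qquad|\nabla\chi_j|\le \frac C{h(z_j)},\qquad|\nabla^2\chi_j|\le \frac C{h(z_j)^2}.
\end{equation}
The constants are absolute, and $\frac9{10}\le h/h(z_j)\le\frac{11}{10}$ in $D_j$.

\begin{Theorem}\label{weight}
Let $b:\R^2\to\C$ satisfy $\|b\|_{2,\infty}\le1$, and let $t\ge1$. There are real functions $w$ and $\Theta\in W^{2,\infty}(\R^2)$ with the following properties, in which all constants are absolute.

{\rm(a)} $1\le w\le Ct^{1/3}$, and $h:=(tw)^{-1/2}$ has Lipschitz constant at most $1$.

{\rm(b)} In each disc $B(z_0,h(z_0)/10)$ there is a Lipschitz function $s$ such that
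$$|s|\le1,\qquad|\nabla s|+t\,|s^2-b|\le Cw(z_0).$$

{\rm(c)} $|\Theta|+|\nabla\Theta|\le C$ and $\nabla^2\Theta=H+O(1)$, where the matrix $H$ is positive semidefinite and $\tr H\ge cw-C$.
\end{Theorem}
\begin{proof}
Define
\begin{equation*}
g:=|\nabla b|+t^{-1/2},\qquad\varrho:=(g/t)^{2/3},\qquad m:=|b|+\varrho,\qquad w:=1+g\,m^{-1/2}.
\end{equation*}
Then $g\le2$, $\varrho\ge1/t$ and $gm^{-1/2}\le g^{2/3}t^{1/3}$, which gives the bounds for $w$. Moreover $|\nabla g|\le1$ and $|\nabla\varrho|\le g^{-1/3}t^{-2/3}\le g$, so that $|\nabla m|\le2g$. It follows that
$$|\nabla w|\le m^{-1/2}+g^2m^{-3/2}\le t^{1/2}+w^{3/2}g^{1/2}\varrho^{-3/4}\le2t^{1/2}w^{3/2}.$$
Hence $|\nabla h|\le1$, and (a) is proved.

To prove (b), let $g,\varrho,m,w,h$ stand for their values at $z_0$. We have
$$h\le t^{-1/2}\le g,\qquad gh\le(g/t)^{1/2}m^{1/4}=\varrho^{3/4}m^{1/4}\le m.$$
Thus $|\nabla b|\le2g$ and $|b-b(z_0)|\le m/5$ in the disc. We distinguish two cases.

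(i) If $|b(z_0)|\le\varrho$, we take $s=0$. Since $m\le2\varrho$, we have in the disc $t|b|\le2t\varrho=2g\varrho^{-1/2}\le Cw$.

(ii) If $|b(z_0)|>\varrho$, then $|b(z_0)|\ge m/2$, and so $|b|\ge3m/10$ in the disc. We take for $s$ a continuous square root of $b$, and obtain $|\nabla s|=|\nabla b|/(2|b|^{1/2})\le Cw$.

We turn to (c). Let $\beta$ be the real or the imaginary part of $b$, and put
$$q:=(\beta^2+t^{-2})^{1/2},\qquad\ell:=(|\nabla\beta|^2+q)^{1/2}.$$
This is a length scale of the type used by Fefferman and Phong \cite{FP}. Since $|\nabla(\ell^2)|\le3|\nabla\beta|$, the function $\ell/2$ has Lipschitz constant less than $1$. With the partition \eqref{part} associated with $\ell/2$ we define $\tilde\ell:=\sum_j\ell(z_j)\chi_j^2$. Then
$$c\ell\le\tilde\ell\le C\ell,\qquad|\nabla\tilde\ell|\le C,\qquad|\nabla^2\tilde\ell|\le C/\ell.$$
Let $f(\beta):=(\beta^2+t^{-2})^{3/4}=q^{3/2}$ and $\Theta_\beta:=f(\beta)/\tilde\ell$. We have $f\le\ell^3$, $|f'|\le\frac32\ell$, $|\nabla\beta|\le\ell\le2$, and
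$$f''=\tfrac32q^{-1/2}-\tfrac34\beta^2q^{-5/2}\ge\tfrac34q^{-1/2}.$$
By the product rule, $|\Theta_\beta|\le C\ell^2$, $|\nabla\Theta_\beta|\le C\ell$, and
$$\nabla^2\Theta_\beta=H_\beta+O(1),\qquad H_\beta:=\frac{f''(\beta)}{\tilde\ell}\,\nabla\beta\otimes\nabla\beta.$$
The matrix $H_\beta$ is positive semidefinite. As $q\le|b|+1/t\le m$,
$$\tr H_\beta\ge\frac{c\,|\nabla\beta|^2}{q^{1/2}(|\nabla\beta|+q^{1/2})}\ge c\Bigl(\frac{|\nabla\beta|}{q^{1/2}}-1\Bigr)\ge c\Bigl(\frac{|\nabla\beta|}{m^{1/2}}-1\Bigr).$$
Finally, $w\le2+|\nabla b|\,m^{-1/2}$. Therefore $\Theta:=\Theta_{\re b}+\Theta_{\im b}$ satisfies (c).
\end{proof}

\section{Estimates of Carleman type}\label{sc}
This section deals with first order systems. A square matrix will be called admissible if its eigenvalues are not real and have algebraic multiplicity at most two. The estimate below loses one derivative, as is usual in the presence of double characteristics (see \cite{LR}).

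\begin{Theorem}\label{car}
Let $A_0$ be an admissible matrix. There are positive constants $a,\delta,\tau_0,C$, depending only on $A_0$, with the following property. If $\|A-A_0\|_{2,\infty}\le\delta$ and $\tau\ge\tau_0$, then there is a real Lipschitz function $\psi$ in the ring $\frac14<|z|<5$ such that
\begin{equation}\label{close}
\bigl|\psi-\tau|z|^{-a}\bigr|\le\frac\tau4\,(2^{-a}-3^{-a})
\end{equation}
and
\begin{equation}\label{car1}
\|e^\psi U\|_{L^2}\le C\,\|e^\psi(\partial_y-A\partial_x)U\|_{L^2}
\end{equation}
for all $U\in H^1(\R^2)$ supported in $\{\frac12\le|z|\le4\}$.
\end{Theorem}

We first prove two lemmas in a disc $D$ in which the convexity of the weight has a fixed lower bound. For $\mu\in\C$ let
$$\cL_\mu\psi:=\psi_{yy}-2\re\mu\;\psi_{xy}+|\mu|^2\psi_{xx}.$$
In both lemmas $\cM$ is a compact subset of $\C\setminus\R$, $\tau$ and $w$ are positive numbers, and $\psi\in W^{2,\infty}(D)$ is a real function such that
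\begin{equation}\label{hyp}
1\le w\le C_0\tau,\qquad|\nabla\psi|\le C_0\tau,\qquad\cL_\mu\psi\ge\frac{\tau w}{C_0}\quad\text{for all }\mu\in\cM.
\end{equation}
We write
$$\kappa:=\tau w,\qquad\sigma:=(\tau/w)^{1/2},\qquad\|f\|_\psi:=\|e^\psi f\|_{L^2(D)}.$$
The constants in the lemmas depend only on $C_0$, $\cM$ and the size of the matrices.

\begin{lemma}\label{one}
There is $\epsilon_0>0$ such that, if $\mu:D\to\cM$ is Lipschitz, $|\nabla\mu|\le\epsilon_0w$, and $Z:=\partial_y-\mu\partial_x$, then
\begin{equation*}
\kappa^{1/2}\|u\|_\psi+\sigma^{-1}\|\nabla u\|_\psi\le C\|Zu\|_\psi\qquad\text{for all }u\in H^1_0(D).
\end{equation*}
\end{lemma}
\begin{proof}
Let $f:=e^\psi u$, $\bar Z:=\partial_y-\bar\mu\partial_x$, $Tf:=Zf-(Z\psi)f$ and $T'f:=\bar Zf+(\bar Z\psi)f$. Then $e^\psi Zu=Tf$, and expanding the squares we find
$$|Tf|^2-|T'f|^2=4\im\mu\,\im(f_x\bar f_y)-2\re\bigl(\bar Z\psi\;Z|f|^2\bigr).$$
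For smooth $f$ we have $2\im(f_x\bar f_y)=\partial_x\im(f\bar f_y)-\partial_y\im(f\bar f_x)$. We integrate by parts in both terms and pass to $H_0^1(D)$ by density. With the norm of $L^2(D)$, the result is
\begin{equation}\label{comm}
\|Tf\|^2-\|T'f\|^2\ge2\int_D\cL_\mu\psi\,|f|^2-C\int_D|\nabla\mu|\,|f|\,\bigl(|\nabla f|+\tau|f|\bigr).
\end{equation}
Since $\mu$ stays away from the real axis,
\begin{equation}\label{grad}
|\nabla f|\le C(|Zf|+|\bar Zf|)\le C(|Tf|+|T'f|+\tau|f|).
\end{equation}
By \eqref{grad} and the inequality $w\le C\kappa^{1/2}$, the last term of \eqref{comm} has absolute value at most $C\epsilon_0(\kappa\|f\|^2+\|Tf\|^2+\|T'f\|^2)$. For small $\epsilon_0$ we conclude from \eqref{hyp} that $\kappa\|f\|^2+\|T'f\|^2\le C\|Tf\|^2$. Then \eqref{grad} gives $\|\nabla u\|_\psi\le C(1+\tau\kappa^{-1/2})\|Tf\|\le C\sigma\|Tf\|$.
\end{proof}

\begin{lemma}\label{two}
There is $\epsilon_1>0$ with the following property. Let $\lambda,s$ be scalar Lipschitz functions in $D$, and let $N$ be a Lipschitz matrix with $N^2=bI$, $b$ scalar. Suppose that $\lambda\pm s\in\cM$ and
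\begin{equation}\label{small}
|\nabla\lambda|+|\nabla s|+|\nabla N|+\tau|s^2-b|\le\epsilon_1w.
\end{equation}
Then, for $U\in H^1_0(D)$ and $F:=\partial_yU-(\lambda+N)\partial_xU$,
\begin{equation*}
\kappa^{1/2}\Bigl(\|U\|_\psi+\sigma\sum_\pm\|(N\pm s)U\|_\psi\Bigr)\le C\Bigl(\|F\|_\psi+\sigma\sum_\pm\|(N\pm s)F\|_\psi\Bigr).
\end{equation*}
\end{lemma}
\begin{proof}
Put $Z_\pm:=\partial_y-(\lambda\pm s)\partial_x$ and $V:=(N+s)U$. Since $(N+s)N=s(N+s)+b-s^2$, we have
\begin{align}
Z_+V&=(N+s)F+\bigl(Z_+(N+s)\bigr)U+(b-s^2)\partial_xU,\label{id1}\\
Z_-U&=F+\partial_xV-\bigl(\partial_x(N+s)\bigr)U.\label{id2}
\end{align}
Let $\Lambda:=\kappa^{1/2}\|U\|_\psi+\sigma^{-1}\|\nabla U\|_\psi$, and notice that $\Lambda=\sigma w(\|U\|_\psi+\tau^{-1}\|\nabla U\|_\psi)$. We apply Lemma \ref{one} to the components of $V$. From \eqref{id1} and \eqref{small},
$$\sigma\kappa^{1/2}\|V\|_\psi+\|\nabla V\|_\psi\le C\sigma\|Z_+V\|_\psi\le C\sigma\|(N+s)F\|_\psi+C\epsilon_1\Lambda.$$
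We apply it next to the components of $U$. From \eqref{id2} and $w\le C\kappa^{1/2}$,
$$\Lambda\le C\|F\|_\psi+C\|\nabla V\|_\psi+C\epsilon_1\Lambda.$$
For small $\epsilon_1$ these two inequalities give
$$\Lambda+\sigma\kappa^{1/2}\|V\|_\psi\le C\|F\|_\psi+C\sigma\|(N+s)F\|_\psi.$$
The lemma follows by adding the same estimate with $-s$ in place of $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{car}]
We introduce a parameter $\epsilon\in(0,1)$, to be fixed at the end. The constants $C$, $c$ depend only on $A_0$, and not on $\epsilon$.

We begin by splitting the system. Let $\lambda_1,\dots,\lambda_J$ be the distinct eigenvalues of $A_0$, and let $\cM$ be the union of disjoint closed discs centered at them which do not meet $\R$. For $A$ close to $A_0$, let $\Pi_i(A)$ be the Riesz projection of $A$ for the $i$-th disc, and let $S:=\sum_i\Pi_i(A_0)\Pi_i(A)$. Then $S\,\Pi_i(A)=\Pi_i(A_0)S$. Hence, in a fixed basis, $SAS^{-1}$ is block diagonal with blocks of size one or two. We write the $i$-th block as $\lambda+N$ with $\lambda$ scalar and $\tr N=0$. Then $N^2=bI$, where $b=-\det N$.

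The quantities $S,\lambda,N,b$ are analytic functions of $A$, and at $A=A_0$ we have $S=I$, $\lambda=\lambda_i$, $b=0$. So we can choose $\delta=\delta(\epsilon)$ in such a way that, as functions of $z$, they satisfy $|N|\le C$ and
\begin{equation}\label{eps}
\|S-I\|_{2,\infty}+\|\lambda-\lambda_i\|_{2,\infty}+\|\nabla N\|_{L^\infty}+\|b\|_{2,\infty}\le\epsilon^2.
\end{equation}

Next we define the weight. Let $\tau\ge\tau_0:=1/\epsilon$. For the $i$-th block we apply Theorem \ref{weight} to $\epsilon^{-2}b$ with $t:=\epsilon\tau$, and obtain functions $w_i$, $\Theta_i$. We set
$$\psi:=\tau\Bigl(|z|^{-a}+\eta\sum_{i=1}^J\Theta_i\Bigr).$$
The operators $\cL_\mu$, $\mu\in\cM$, are uniformly elliptic, and the Hessian of $|z|^{-a}$ has the eigenvalues $a(a+1)|z|^{-a-2}$ and $-a|z|^{-a-2}$. We fix $a$ so large that $\cL_\mu|z|^{-a}\ge c>0$ in the ring $\frac14<|z|<5$. By Theorem \ref{weight}(c), $\cL_\mu\Theta_i\ge cw_i-C$. Therefore we can fix $\eta>0$, independently of $\epsilon$, so that \eqref{close} holds and, in the ring,
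\begin{equation}\label{conv}
|\nabla\psi|\le C\tau,\qquad\cL_\mu\psi\ge c\,\tau w_i\quad\text{for all }\mu\in\cM,\ i=1,\dots,J.
\end{equation}

Now we estimate one block. We omit its index and put $L:=\partial_y-(\lambda+N)\partial_x$. From now on $w$, $h=(\epsilon\tau w)^{-1/2}$ and $\sigma=(\tau/w)^{1/2}\ge c$ are functions of $z$. At each point we consider the norm
$$[X]:=(1+\sigma|b|^{1/2})|X|+\sigma|NX|.$$
Since $N^2=bI$, $|b|\le1$ and $|N|\le C$, it satisfies
\begin{equation}\label{norm}
|X|\le[X]\le C\sigma|X|,\qquad[NX]\le C[X].
\end{equation}

Take the partition \eqref{part} associated with $h$. The discs $D_j$ which meet $\{\frac12\le|z|\le4\}$ lie in the ring, because $h\le1$. In each of them $w$ is comparable with $w(z_j)$. Multiplying by $\epsilon$ the function given by Theorem \ref{weight}(b), we obtain a function $s$ in $D_j$ with
$$|s|\le\epsilon,\qquad|\nabla s|+\tau|s^2-b|\le C\epsilon\,w(z_j).$$
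In particular $\sigma\bigl||s|-|b|^{1/2}\bigr|\le\sigma|s^2-b|^{1/2}\le C$. Hence, in $D_j$, the norm $[X]$ is comparable with $|X|+\sigma(z_j)\sum_\pm|(N\pm s)X|$. By \eqref{eps} and \eqref{conv}, for small $\epsilon$ the hypotheses of Lemma \ref{two} hold in $D_j$ with the number $w(z_j)$, and with $C_0$ independent of $\epsilon$, $\tau$ and $j$. Thus, for $W\in H^1(\R^2)$ supported in $\{\frac12\le|z|\le4\}$,
$$\int e^{2\psi}\,\tau w\,[\chi_jW]^2\le C\int e^{2\psi}\,[L(\chi_jW)]^2.$$
We have $L(\chi_jW)=\chi_jLW+(\partial_y\chi_j-\lambda\partial_x\chi_j)W-(\partial_x\chi_j)NW$, and $|\nabla\chi_j|^2\le C\epsilon\tau w$ in $D_j$. We use the second part of \eqref{norm} and add up in $j$ to obtain
$$\int e^{2\psi}\,\tau w\,[W]^2\le C\int e^{2\psi}\,[LW]^2+C\epsilon\int e^{2\psi}\,\tau w\,[W]^2.$$
The last term is absorbed when $\epsilon$ is small. As $w\ge1$ and $\sigma^2\le\tau$, the first part of \eqref{norm} then yields $\|e^\psi W\|_{L^2}\le C\|e^\psi LW\|_{L^2}$.

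Finally, we apply this inequality to the components of $SU$ which correspond to the different blocks. By \eqref{eps},
$$\|e^\psi U\|_{L^2}\le C\|e^\psi(\partial_y-A\partial_x)U\|_{L^2}+C\epsilon^2\|e^\psi U\|_{L^2},$$
and \eqref{car1} follows on fixing $\epsilon$ small enough.
\end{proof}

\section{Solutions with rapid decay}\label{sd}
In this section $d\ge2$, $z=(x,y)\in\R^{d-1}\times\R$, and $\bn$ is the unit vector of the $y$-axis. Given a unit vector $\theta\in\R^{d-1}$, the \emph{decay rates} of a tensor in the direction $\theta$ are the $2d$ roots $\rho$ of $\det\Gamma(\theta,i\rho)=0$. They correspond to the solutions $e^{i\xi\theta\cdot x-\xi\rho y}f$ of the system with constant coefficients. We will see that continuation fails if the decay rates of a layered medium can increase by a sufficiently large total amount in a finite distance.

Let $\ell_k\ge k^{-2}$, $k\ge k_0\ge2$, be a summable sequence with $\ell_{k+1}/\ell_k\to1$. We put
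$$y_k:=-\sum_{j\ge k}\ell_j,\qquad I_k:=[\,y_k-\ell_k/2,\ y_{k+1}+\ell_k/2\,],$$
and suppose $k_0$ so large that $I_k\subset(-\infty,0)$. A quantity defined on each $I_k$ is called \emph{tame} if it is bounded there by $Ck^C$, with $C$ independent of $k$.

\begin{Theorem}\label{paste}
Let $\bC(y)$ be an elastic tensor which is $C^1$ in $\R$ and $C^\infty$ for $y<0$, and each of whose derivatives is tame. Suppose that there are unit vectors $\theta_k$ and continuous functions $\rho_k:I_k\to[\frac12,2]$ such that:

{\rm(H1)} For $y\in I_k$ the decay rates of $\bC(y)$ in the direction $\theta_k$ are real and simple, the reciprocals of their differences are tame, and $\rho_k(y)$ is one of them.

{\rm(H2)} The product $\prod_{j=k_0}^k\rho_j(y_{j+1})/\rho_j(y_j)$ grows faster than every power of $k$.

\noindent Then there are $\bD,v\in C^\infty(\R^d)$, both equal to zero for $y\ge0$, such that all the derivatives of $\bD$ are bounded, $\bC+\bD$ is an elastic tensor, $\dv((\bC+\bD)E(v))=0$ in $\R^d$, and the support of $v$ contains the hyperplane $y=0$.
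\end{Theorem}

We define the frequencies of the modes by $\xi_{k_0}=1$ and
\begin{equation}\label{freq}
\xi_{k+1}\,\rho_{k+1}(y_{k+1})=(1-k^{-2})\,\xi_k\,\rho_k(y_{k+1}).
\end{equation}
Then $\frac18\le\xi_{k+1}/\xi_k\le4$. Since $\prod(1-k^{-2})>0$, it follows from (H2) that $\xi_k$ grows faster than every power of $k$. Consequently a tame quantity is $o(\xi_k^{\,\alpha})$ for every $\alpha>0$.

\begin{lemma}\label{mode}
For large $k$ the system $\dv(\bC E(v))=0$ has, for $y\in I_k$, a solution $e^{i\xi_k\theta_k\cdot x}f_k(y)$ with the following properties. If $v_k$ denotes its real part, there is a positive function $a_k(y)$ such that
\begin{gather}
a_k'/a_k=-\xi_k\rho_k+O(k^C),\qquad|f_k^{(j)}|\le C_j\,\xi_k^{\,j}a_k\quad(j\ge0),\label{amp}\\
|E(v_k)|\ge c\,\xi_ka_k\quad\text{in }\R^{d-1}\times I_k.\label{strain}
\end{gather}
The constants are independent of $k$. Moreover, $\rho_k'$ is tame.
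\end{lemma}
\begin{proof}
We write $\xi,\theta,f$ for $\xi_k,\theta_k,f_k$. In terms of $\Phi:=(f,f'/\xi)$ the system reads
\begin{equation}\label{ode}
\Phi'=(\xi M+R)\Phi.
\end{equation}
Here $M$ is a bounded companion matrix, $R$ collects the terms which contain $\bC'$, and $R$ and all the derivatives of $M$ and $R$ are tame. The eigenvalues of $M$ are $-\rho^{(1)},\dots,-\rho^{(2d)}$, where the $\rho^{(j)}$ are the decay rates, numbered so that $\rho^{(1)}=\rho_k$. Its spectral projections are
$$\Pi_j=\prod_{i\ne j}\frac{M+\rho^{(i)}}{\rho^{(i)}-\rho^{(j)}},$$
and $(\rho^{(j)})'=-\tr(\Pi_jM')$. By (H1), $\Pi_j$, $(\rho^{(j)})'$ and $\Pi_j'$ are tame.

We choose unit eigenvectors $e_j(y)$ with $e_j'$ orthogonal to $e_j$, so that $|e_j'|\le|\Pi_j'|$. If $S$ is the matrix with columns $e_j$, then $S$, $S^{-1}$ and $S'$ are tame. Thus $\Psi:=S^{-1}\Phi$ satisfies $\Psi'=(-\xi\operatorname{diag}(\rho^{(j)})+\widetilde R)\Psi$ with $\widetilde R$ tame. We look for a solution $\Psi=\phi\,(1,Y)$, with $\phi$ scalar and $Y=(Y_2,\dots,Y_{2d})$. The equations become
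\begin{align*}
\phi'/\phi&=-\xi\rho_k+\bigl(\widetilde R(1,Y)\bigr)_1,\\
Y_j'-\xi(\rho_k-\rho^{(j)})Y_j&=\bigl(\widetilde R(1,Y)\bigr)_j-Y_j\bigl(\widetilde R(1,Y)\bigr)_1.
\end{align*}
Each difference $\rho_k-\rho^{(j)}$ has constant sign in $I_k$. We prescribe $Y_j=0$ at the left end of $I_k$ if it is negative, and at the right end if it is positive. With this condition the operator on the left of the second equation has an inverse of norm $O(k^C/\xi)$ in $C(I_k)$. For large $k$, the contraction principle in the unit ball gives a solution with $|Y|=O(k^C/\xi)$. Therefore
$$\Phi=\phi\,\bigl(e_1+O(k^C/\xi)\bigr).$$
With $a_k:=|\phi|$ we obtain the first part of \eqref{amp}, and the second follows by differentiating \eqref{ode}.

It remains to prove \eqref{strain}. Let $\zeta:=(\theta,i\rho_k)$. We have $e_1=(f_0,-\rho_kf_0)$, where $\Gamma(\zeta)f_0=0$ and $|f_0|\ge c$. With $X:=f_0\odot\zeta$,
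$$E(v_k)=\re\Bigl(i\xi\phi\,e^{i\xi\theta\cdot x}\bigl(X+O(k^C/\xi)\bigr)\Bigr).$$
Now $|X|^2\ge\frac12|f_0|^2|\zeta|^2\ge c$, while $\bC X:X=f_0\cdot\Gamma(\zeta)f_0=0$. Hence, for every complex number $p$ of modulus one,
$$\bC\re(pX):\re(pX)=\tfrac12\,\bC X:\bar X\ge c.$$
This gives \eqref{strain} for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{paste}]
We consider only indices $k\ge k_1$, with $k_1$ large. Let $\delta_k:=\xi_k^{-1/4}$. The intervals $J_k:=[y_{k+1}-2\delta_k,\,y_{k+1}+2\delta_k]$ are pairwise disjoint, and $J_k\subset I_k\cap I_{k+1}$. We denote by $J_k^-$ and $J_k^+$ the first and the last quarter of $J_k$.

Multiplying the modes by positive constants, we can assume that $a_{k_1}(y_{k_1})=1$ and $a_{k+1}(y_{k+1})=a_k(y_{k+1})$. By \eqref{freq} and Lemma \ref{mode}, in $J_k$ we have
$$\Bigl(\log\frac{a_{k+1}}{a_k}\Bigr)'=k^{-2}\xi_k\rho_k(y_{k+1})+O(k^C\xi_k\delta_k)\ge\xi_k^{3/4}.$$
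It follows that
\begin{equation}\label{dom}
a_{k+1}\le e^{-\xi_k^{1/2}}a_k\ \text{ in }J_k^-,\qquad a_k\le e^{-\xi_k^{1/2}}a_{k+1}\ \text{ in }J_k^+.
\end{equation}

For $k>k_1$, let $\chi_k(y)$ be a smooth cutoff function which rises from $0$ to $1$ in the interior of $J_{k-1}^-$, falls from $1$ to $0$ in the interior of $J_k^+$, and satisfies $|\chi_k^{(j)}|\le C_j\xi_k^{\,j}$. We define $\chi_{k_1}$ in the same way, except that it equals $1$ on the whole half line to the left of $J_{k_1}^+$, and we extend $f_{k_1}$ to this half line by solving \eqref{ode}. Put
$$v:=\sum_{k\ge k_1}\chi_kv_k\quad\text{for }y<0,\qquad v:=0\quad\text{for }y\ge0.$$
By \eqref{amp} each $a_k$ is decreasing, and $a_k(y_k)\le\exp(-\xi_{k-1}\ell_{k-1}/4)$ for $k>k_1$. Thus, in the support of $\chi_k$,
$$a_k\le\exp\bigl(-c\,\xi_kk^{-2}+C\xi_k^{3/4}\bigr)\le e^{-\xi_k^{1/2}}.$$
So $v$ and all its derivatives tend to zero uniformly as $y\uparrow0$, and $v\in C^\infty(\R^d)$. By \eqref{strain}, $E(v)$ has no zeros on the hyperplanes $y=\frac12(y_k+y_{k+1})$. Hence the support of $v$ contains $\{y=0\}$.

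The error $\dv(\bC E(v))$ is supported in the strips $y\in J_k^\pm$, and we remove it by changing the tensor there. We describe the procedure for $J_k^-$; for $J_k^+$ the two modes exchange their roles. In this strip $v=v_k+\chi_{k+1}v_{k+1}$. With $\xi:=\xi_{k+1}$ and $\theta:=\theta_{k+1}$, the error has the form $\re(e^{i\xi\theta\cdot x}g(y))$, where $g$ is supported in the interior of $J_k^-$ and $|g^{(j)}|\le C_j\xi^{j+2}a_{k+1}$. We regard $\theta$ as a vector of $\R^d$ orthogonal to $\bn$, and define
\begin{gather*}
g_n:=g\cdot\bn,\qquad q:=g-g_n\bn-\frac{g_n'}{i\xi}\,\theta,\\
\Sigma_0:=\frac1{i\xi}\bigl(2g_n\,\theta\odot\bn+2\,q\odot\theta-(q\cdot\theta)\,\theta\otimes\theta\bigr).
\end{gather*}
Then $i\xi\Sigma_0\theta+\Sigma_0'\bn=g$. Therefore the real symmetric matrix $\Sigma:=\re(e^{i\xi\theta\cdot x}\Sigma_0)$, which is supported in the strip, satisfies $\dv\Sigma=\dv(\bC E(v))$ there.

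Let $E:=E(v)$. By \eqref{amp}, \eqref{strain} and \eqref{dom}, in the strip we have
$$|E|\ge c\,\xi_ka_k,\qquad|\nabla^jE|\le C_j\xi_k^{\,j+1}a_k,\qquad|\nabla^j\Sigma|\le C_j\xi_k^{\,j+1}e^{-\xi_k^{1/2}}a_k.$$
We define a symmetric map on symmetric matrices by
$$\bD X:=-\frac{(E:X)\,\Sigma+(\Sigma:X)\,E}{|E|^2}+\frac{(\Sigma:E)(E:X)}{|E|^4}\,E.$$
It satisfies $\bD E=-\Sigma$ and $|\nabla^j\bD|\le C_j\xi_k^{\,j}e^{-\xi_k^{1/2}}$. We set $\bD=0$ outside the strips. Then $\bD$ is smooth in $\R^d$, with bounded derivatives, and $\dv((\bC+\bD)E(v))=0$. If $k_1$ is large, $|\bD|\le c_0/2$, and $\bC+\bD$ is an elastic tensor.
\end{proof}

\section{Proofs of Theorem I and Theorem II}\label{sm}

\begin{proof}[Proof of Theorem I]
We first reduce \eqref{ineq} to a first order system. The functions $U_j:=\partial_x^{n-1-j}\partial_y^ju$, $0\le j\le n-1$, satisfy
$$\partial_yU_j=\partial_xU_{j+1}\quad(j\le n-2),\qquad\partial_yU_{n-1}=-a_n^{-1}\sum_{j<n}a_j\partial_xU_j+a_n^{-1}Pu.$$
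The companion matrix of this system has as eigenvalues the roots of $\det\sum_j a_j\mu^j$, with the same multiplicities. Let $U$ be the vector formed by the $U_j$ and by all the scalar components $f_1,f_2,\dots$ of the derivatives of $u$ of order at most $n-2$. For any constants $\mu_l$ we have $\partial_yf_l-\mu_l\partial_xf_l=O(|U|)$. We choose them nonreal, distinct, and larger in modulus than all the roots which occur for tuples in $\mathcal K$. In this way
$$|\partial_yU-A\partial_xU|\le K'|U|,$$
where $A\in W^{2,\infty}(\Omega)$ takes its values in a compact set $\mathcal A$ of admissible matrices.

Fix $\chi_0\in C_0^\infty(B_6)$ with $\chi_0=1$ in $B_5$. If $B(z_0,6r)\subset\Omega$, $r\le1$, and $A_0\in\mathcal A$, the matrix
$$A_r(z):=A_0+\chi_0(z)\bigl(A(z_0+rz)-A_0\bigr)$$
satisfies $\|A_r-A_0\|_{2,\infty}\le C(|A(z_0)-A_0|+r)$. By the compactness of $\mathcal A$ there are $r_0>0$ and a finite set of matrices $A_0$ such that, for every $z_0$ and $r\le r_0$, Theorem \ref{car} applies to $A_r$ with one of them. The function $U_r(z):=U(z_0+rz)$ satisfies $|\partial_yU_r-A_r\partial_xU_r|\le K'r|U_r|$ in $B_5$.

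Let $\chi$ be a smooth function supported in $\{\frac12\le|z|\le4\}$ and equal to $1$ for $1\le|z|\le3$. We apply \eqref{car1} to $\chi U_r$. After decreasing $r_0$ we can absorb the term with the factor $K'r$, and we obtain $\|e^\psi\chi U_r\|_{L^2}\le C\|e^\psi|\nabla\chi|\,U_r\|_{L^2}$. By \eqref{close}, the values of $\psi$ for $1\le|z|\le2$ exceed those for $3\le|z|\le4$ by at least $c\tau$. Therefore
$$\|U_r\|_{L^2(B_2)}\le Ce^{C\tau}\|U_r\|_{L^2(B_1)}+Ce^{-c\tau}\|U_r\|_{L^2(B_4)}$$
for $\tau\ge\tau_0$ and, with a larger constant, for all $\tau\ge0$. Minimizing in $\tau$ we arrive at the three disc inequality
\begin{equation}\label{three}
\|U\|_{L^2(B(z_0,2r))}\le C\,\|U\|_{L^2(B(z_0,r))}^{\nu_0}\,\|U\|_{L^2(B(z_0,4r))}^{1-\nu_0},
\end{equation}
where $C$ and $\nu_0\in(0,1)$ do not depend on $z_0$ or on $r\le r_0$.

Since $\Omega$ is connected, for small $r$ we can cover $\overline G$ by finitely many discs of radius $r$, and join each of them to a disc contained in $\omega$ by a finite chain of discs whose consecutive centers are at distance at most $r$ and for which \eqref{three} is available. Iterating \eqref{three} along these chains, as in \cite{ARRV}, we obtain \eqref{hol}.
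\end{proof}

\begin{proof}[Proof of Theorem II]
(i) By interior elliptic regularity $v\in H^2_{loc}(\Omega)$, and \eqref{el} implies \eqref{ineq} with $n=2$ and $\sum_ja_j\mu^j=\Gamma(1,\mu)$. This matrix is positive definite for real $\mu$, and so is $a_2=\Gamma(0,1)$. Hence its determinant is a real polynomial of degree four without real roots. The roots come in conjugate pairs, so none of them is more than double. The tuples which arise from tensors with a given $c_0$ form a compact set. We apply Theorem I in a connected open set which contains $\overline\omega\cup\overline G$ and has compact closure in $\Omega$, with a disc compactly contained in $\omega$ in place of $\omega$. Interior estimates then allow us to replace the $H^1$ norms on the right of \eqref{hol} by the norms of $L^2(\omega)$ and $L^2(\Omega)$.

For \eqref{pl} we have $u\in H^4_{loc}(\Omega)$, and \eqref{ineq} holds with $n=4$ because $\nabla\bC$ and $\nabla^2\bC$ are bounded. The symbol $\bC(\zeta\otimes\zeta):(\zeta\otimes\zeta)$, $\zeta=(1,\mu)$, is again a real quartic without real roots, and the same argument applies.

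\smallskip
(ii) We use the tensor $\bC X:X=2|X|^2+\gamma(y)X_{11}^2$ and $\theta_k=1$. By \eqref{ex} with $r=1-\rho^2$, for small $\gamma>0$ its decay rates are the four real numbers $\pm\rho^+$, $\pm\rho^-$, where
$$\rho^\pm(\gamma)=1\pm\sqrt{\gamma/8}+O(\gamma).$$
Let $\ell_k:=1/(k\log^2k)$ and $s_k:=(\log k)/k$ for $k\ge k_0$, with $k_0$ large. We set $\gamma(y_k):=s_k^2$ for even $k$ and $\gamma(y_k):=4s_k^2$ for odd $k$. With a fixed smooth nondecreasing function $\chi$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$, we define
$$\gamma(y):=\gamma(y_k)+\bigl(\gamma(y_{k+1})-\gamma(y_k)\bigr)\,\chi\Bigl(\frac{y-y_k}{\ell_k}\Bigr)\qquad\text{for }y_k\le y\le y_{k+1}.$$
We take $\gamma$ constant for $y\le y_{k_0}$ and zero for $y\ge0$.

In $I_k$ the function $\gamma$ is comparable with $s_k^2$, and $|\gamma^{(j)}|\le C_js_k^2\ell_k^{-j}$. Thus the derivatives of $\bC$ are tame. For each $\alpha<1$ we have $s_k^2\ell_k^{-1-\alpha}\to0$. Since $\gamma'(y_k)=0$ for all $k$, it follows that $\gamma\in C^{1,\alpha}(\R)$.

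We take $\rho_k:=\rho^+(\gamma)$ for even $k$, when $\gamma$ increases in $[y_k,y_{k+1}]$, and $\rho_k:=\rho^-(\gamma)$ for odd $k$, when it decreases. The rates differ by at least $cs_k$, which gives (H1). In both cases $\rho_k(y_{k+1})/\rho_k(y_k)\ge1+cs_k$, so the product in (H2) is at least $c\exp(c\log^2k)$. Theorem \ref{paste} gives the required solution $v$ for the tensor $\widetilde\bC:=\bC+\bD$.

For the plate equation, let $X^\perp$ denote the cofactor matrix of a symmetric $2\times2$ matrix $X$. The map $X\mapsto X^\perp$ is an orthogonal involution. The stress $\widetilde\bC E(v)$ is $C^1$, symmetric and divergence free, so it equals $(\nabla^2u)^\perp$ for an Airy function $u\in C^3(\R^2)$. After subtracting an affine function, $u=0$ for $y\ge0$. The formula $\bC^*X:=(\widetilde\bC^{-1}X^\perp)^\perp$ defines an elastic tensor with the regularity of $\widetilde\bC$, and $\dv\dv(\bC^*\nabla^2u)=\dv\dv(E(v)^\perp)=0$.

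\smallskip
(iii) Let $d=3$ and consider the constant orthotropic tensor
$$\bC_0X:X=2|X|^2+\gamma_1X_{11}^2+\gamma_2X_{22}^2,\qquad\gamma_1=-1-\tfrac{\sqrt3}2,\quad\gamma_2=-1+\tfrac{\sqrt3}2.$$
It is positive definite because $\gamma_1,\gamma_2>-2$. Its symbol is
$$\Gamma(\zeta)=(\zeta\cdot\zeta)I+\operatorname{diag}(\gamma_1\zeta_1^2,\gamma_2\zeta_2^2,0)+\zeta\otimes\zeta.$$
For $\theta=(\cos\vartheta,\sin\vartheta)$, $q:=\cos^2\vartheta$ and $r:=1-\rho^2$, the determinant of $\Gamma(\theta,i\rho)$ equals
$$p(r,q)=(2r-1)(r+\gamma_1q)\bigl(r+\gamma_2(1-q)\bigr)+r^2+(\gamma_1+\gamma_2)\,q(1-q)\,r.$$
Since $\gamma_1+\gamma_2=-2$ and $\gamma_1\gamma_2=\frac14$, we have
$$p(r,\tfrac12)=(2r-1)(r-\tfrac14)^2,\qquad\partial_qp(\tfrac14,\tfrac12)=\frac{\gamma_2-\gamma_1}8=\frac{\sqrt3}8.$$
So, near $(\frac14,\frac12)$, the real zeros of $p$ form a curve $q=\frac12+\frac4{\sqrt3}(r-\frac14)^2+O(|r-\frac14|^3)$. Take $\vartheta=\frac\pi4-\varphi$, so that $q=\frac12+\varphi+O(\varphi^3)$. For small $\varphi>0$ the decay rates of $\bC_0$ are then the six real numbers $\pm\rho^+,\pm\rho^-,\pm\rho^0$, where, for a certain $c_1>0$,
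\begin{equation}\label{branch}
\rho^\pm(\varphi)=\tfrac{\sqrt3}2\pm c_1\sqrt\varphi+O(\varphi),\qquad\rho^0(\varphi)=\tfrac1{\sqrt2}+O(\varphi).
\end{equation}

We now twist this medium. Let $R_y$ be the rotation about the $y$-axis which increases $\vartheta$ by $y$, and put
$$\bC(y)X:=R_y\,\bC_0(R_y^TXR_y)\,R_y^T.$$
All the derivatives of $\bC$ are bounded, and the decay rates of $\bC(y)$ in the direction $\theta$ are those of $\bC_0$ in the direction $R_y^T\theta$. Let $\ell_k:=k^{-3/2}$, and let $\theta_k$ have polar angle $\frac\pi4+y_k-\ell_k$. For $y\in I_k$ the direction $R_y^T\theta_k$ corresponds to
$$\varphi=y-y_k+\ell_k\in[\tfrac12\ell_k,\tfrac52\ell_k].$$
We take $\rho_k(y):=\rho^+(y-y_k+\ell_k)$. By \eqref{branch}, for large $k_0$ condition (H1) holds and
$$\frac{\rho_k(y_{k+1})}{\rho_k(y_k)}=\frac{\rho^+(2\ell_k)}{\rho^+(\ell_k)}\ge1+c\,k^{-3/4}.$$
Hence the product in (H2) is at least $c\exp(ck^{1/4})$. Theorem \ref{paste} gives a $C^\infty$ tensor $\widetilde\bC=\bC+\bD$ and a solution $v$ with the required properties.

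For $d>3$ we extend $v$ by zero components, independently of the new variables. It then solves \eqref{el} for the tensor whose quadratic form is $\widetilde\bC X':X'+|X|^2-|X'|^2$, where $X'$ is the $3\times3$ block of $X$ which corresponds to $x_1,x_2,y$.
\end{proof}

\end{document}
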